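\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\proof}{\noindent{\bf Proof:}\quad}
\newcommand{\qed}{\hfill\rule[-1pt]{5pt}{9pt}\medskip}

\newcommand{\p}{{\rm P}}
\newcommand{\np}{{\rm NP}}
\newcommand{\conp}{{\rm coNP}}
\newcommand{\pp}{{\rm PP}}
\newcommand{\pspace}{{\rm PSPACE}}
\newcommand{\up}{{\rm UP}}
\newcommand{\coup}{{\rm coUP}}
\newcommand{\fp}{{\rm FP}}
\newcommand{\sat}{{\rm SAT}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\calc}{{\cal C}}
\newcommand{\snm}{\leq_m^{{\cal SN}/\poly}}
\newcommand{\sntt}{\leq_{1\hbox{-}tt}^{{\cal SN}/\poly}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\suc}{{\rm suc}}

\title{Nondeterministic Hardness Distinguishes Many-One and Turing
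Completeness, and Deterministic Hardness Need Not}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How hard must a complexity class be before its Turing-complete sets
differ from its many-one complete sets? We prove that PSPACE and PP have
Turing-complete sets that are not many-one complete, unless the polynomial
hierarchy collapses. We prove the same for NP, assuming that some NP set
is mildly hard to refute on average for polynomial-size nondeterministic
circuits. The nondeterminism in these hypotheses matters: we construct a
relativized world in which NP does not have circuits of size
$2^{n^{1/5}}$, and yet Turing and many-one reducibility coincide on all of
PSPACE. Thus the 1975 conjecture of Ladner, Lynch, and Selman, that
$\p\neq\np$ forces these reducibilities to differ on NP, is false relative
to an oracle.
\end{abstract}

\section{Introduction}

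This paper compares the two oldest definitions of completeness. Every
many-one complete (m-complete) set is Turing-complete (T-complete). If a
class equals P, the converse holds too, apart from the trivial sets
$\emptyset$ and $\Sigma^*$. So a separation has to start from some kind of
hardness, and we ask which kind. We give three answers.

First, if $\pspace\not\subseteq\np/\poly$, then PSPACE has a T-complete set
that is not m-complete, and likewise for PP (Corollary~\ref{c:pspace}). In
particular, both classes have such sets unless the polynomial hierarchy
collapses. These sets stay incomplete when the many-one reduction is
allowed strong nondeterminism and polynomial advice. For such reductions
our hypothesis is necessary as well as sufficient.

Second, NP has a T-complete set that is not m-complete, provided that some
NP set is hard to refute on average (Theorem~\ref{t:np}). This means that
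every sound polynomial-size nondeterministic refutation procedure
overlooks an inverse-polynomial fraction of the inputs, at all large
lengths. The existence of a polynomial-time computable demi-bit, in the
sense of Rudich~\cite{Rud97}, is more than enough.

Third, there is a recursive oracle relative to which $\up\cap\coup$ does
not have circuits of size $2^{n^{1/5}}$, and every Turing reduction to a
nontrivial PSPACE set can be replaced by a many-one reduction
(Theorem~\ref{t:oracle}). In this world $\p\neq\np$, and every T-complete
set for NP, PP, or PSPACE is m-complete. So no relativizing proof can put
$\p/\poly$ in the place of $\np/\poly$ in our first result.

Let us review what was known. One can ask whether a class that \emph{has}
T-complete sets must \emph{have} m-complete sets. The answer is yes for
classes closed under Turing reductions~\cite{Gur83,Amb86}. Hemaspaandra,
Hemaspaandra, and Hempel~\cite{HHH98} showed that, relative to an oracle,
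it is no for the closure of NP under strong nondeterministic
1-truth-table reductions. They point out that this leaves untouched the
older question of whether the complete sets \emph{themselves} are the
same. That question is our subject.

It goes back to Ladner, Lynch, and Selman~\cite{LLS75}, who also
conjectured that if $\p\neq\np$, then $\leq_T^p$ and $\leq_m^p$ differ on
NP. Selman~\cite{Sel79} obtained this conclusion from
${\rm E}\neq{\rm NE}\cap{\rm coNE}$. To our knowledge, no relativized
counterexample to the conjecture was known, nor any oracle with
$\p\neq\np$ under which the two notions of NP-completeness agree.

For EXP and NEXP, diagonalization separates the completeness notions
outright~\cite{Wat87,BHT91}. For PSPACE, Watanabe and Tang~\cite{WT92}
separated them under either of two hypotheses: that randomized and
deterministic completeness differ in PSPACE, or that PSPACE has a dense
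set almost all of whose members are hard to produce. We know of no earlier
separation for PSPACE or PP from the noncollapse of the polynomial
hierarchy.

For NP, the first separation is that of Lutz and Mayordomo~\cite{LM96},
who assumed that NP does not have p-measure~0. Later work used genericity
or the almost-everywhere hardness of a search problem~\cite{AB00,PS02}.
Gu, Hitchcock, and Pavan~\cite{GHP10} used $2^{n^\epsilon}$-secure one-way
permutations together with
${\rm NEEE}\cap{\rm coNEEE}\not\subseteq{\rm EEE}/\log$. Mandal, Pavan, and
Venugopalan~\cite{MPV14} used the worst-case hardness of finding accepting
computations of a double-exponential time machine. Hitchcock and
Shafei~\cite{HS18} ruled out many-one reductions with a fixed polynomial
amount of advice, assuming that $\np\cap\conp$ does not have p-measure~0.
Each of these hypotheses entails a lower bound of $2^{n^\epsilon}$ or more.
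Ours asks only for superpolynomial hardness of an ordinary NP problem on
random inputs. We do not claim that it is implied by the earlier
hypotheses. Also, several of the earlier complete sets need just two
queries, whereas ours use polynomially many.

\section{Preliminaries}\label{s:prelim}

We use the alphabet $\Sigma=\{0,1\}$ and a standard coding
$\pair{\cdots}$ of finite lists. We write $\chi_A$ for the characteristic
function of $A$ and $\|A\|$ for its cardinality. A set is
\emph{nontrivial} if it is neither $\emptyset$ nor $\Sigma^*$.
Polynomial-time many-one, conjunctive truth-table, and Turing
reducibility are denoted $\leq_m^p$, $\leq_{ctt}^p$, and $\leq_T^p$. A
\emph{certifier} is a nondeterministic polynomial-time procedure with
polynomial advice or, equivalently, a polynomial-size family of
nondeterministic circuits.

\begin{definition}
A total function $f$ is an \emph{${\cal SN}/\poly$ function} if $|f(x)|$ is
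polynomially bounded in $|x|$ and the graph of $f$ is in $\np/\poly$.
\begin{enumerate}
\item $A\snm B$ if there is such an $f$ with $\chi_A(x)=\chi_B(f(x))$ for
all $x$.
\item $A\sntt B$ if there is such an $f$ that maps each $x$ to a pair
$\pair{\alpha,z}$, where $\alpha:\{0,1\}\to\{0,1\}$ and
$\chi_A(x)=\alpha(\chi_B(z))$.
\end{enumerate}
\end{definition}

Both reducibilities include $\leq_m^p$. The second is the strong
nondeterministic 1-truth-table reducibility studied in~\cite{HHH98}, with
advice added. A certifier can evaluate an ${\cal SN}/\poly$ function by
guessing the value and a certificate for it.

\begin{definition}\label{d:hard}
Let $c\geq1$.
\begin{enumerate}
\item A function $h$ is \emph{$c$-certifiable} if some certifier accepts
only pairs of the form $\pair{x,h(x)}$ and, for all large $m$, accepts this
pair for all but at most $2^m/m^c$ of the strings $x\in\Sigma^m$.
\item A \emph{refuter} for $L$ at length $m$ is a nondeterministic circuit
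with $m$ inputs that accepts no member of $L$. It \emph{misses} the strings
in $\Sigma^m-L$ that it does not accept. The set $L$ is \emph{hard to
refute}, with constant $c$, if for every polynomial $p$ and all large $m$,
every refuter of size $p(m)$ misses more than $2^m/m^c$ strings.
\end{enumerate}
\end{definition}

We need explicit dispersers. Guruswami, Umans, and Vadhan~\cite{GUV09}
construct, for all $k\leq\ell$ and $\epsilon>0$, a polynomial-time
computable function ${\rm Ext}:\Sigma^\ell\times\Sigma^d\to\Sigma^{k'}$ with
$d=O(\log\ell+\log(1/\epsilon))$ and $k'\geq k/2$. Its output is within
statistical distance $\epsilon$ of uniform whenever the first argument has
min-entropy at least $k$ and the second is uniform and independent. Take
$k=2m$ and $\epsilon=m^{-c}$, keep $m$ output bits, and list the outputs for
all seeds. This gives the following.

\begin{lemma}\label{l:disperser}
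Fix $c\geq1$. Given a string $\varphi$ and an integer $m$ with
$2\leq m\leq|\varphi|/2$, one can compute in polynomial time a list
$\Gamma_m(\varphi)$ of strings of length $m$ with this property. If $\Phi$
is a set of at least $2^{2m}$ strings of a common length, then all but at
most $2^m/m^c$ strings of length $m$ occur in $\Gamma_m(\varphi)$ for some
$\varphi\in\Phi$.
\end{lemma}

Finally, if $a\geq1$ and
\begin{equation}\label{e:rec}
s(n)\leq n^a\left(1+s(\lfloor\sqrt n\rfloor)\right)
\end{equation}
for all large $n$, then $s(n)=O(n^{3a})$ by induction.

\section{Completeness for PSPACE and PP}\label{s:pspace}

Our sets are built on one principle. To ask the set about a string
$\varphi$, one must also submit the answers to many short problems, which
a disperser derives from $\varphi$. A Turing reduction can learn these
answers from earlier queries. A many-one reduction has to produce them
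unaided. If it asks about many different $\varphi$, then most short
problems are solved somewhere in its range, and a certifier can guess
where. If it asks about few, then it acts as an instance compression.

Attaching auxiliary hard bits to a complete set is an old
device~\cite{LM96,PS02}. Guessing the input of an algorithm whose output
is passed through an extractor is also how Ren, Wang, and
Zhong~\cite{RWZ26} use demi-bits for range avoidance. The next lemma
handles the compression case. It is the covering argument of Fortnow and
Santhanam~\cite{FS11} (see also~\cite{BH08,GHP10}), with a sampling step
added. That step lets us assume that a large range is already attained on
tuples drawn from a set small enough to serve as advice.

\begin{lemma}\label{l:cover}
Let $U\subseteq\Sigma^n$, $t\geq1$, and $F:U^t\to\Sigma^{\leq\ell}$. Say that
$w$ \emph{covers} $x$ if $x$ is a component of some tuple $\psi$ with
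$F(\psi)=w$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] Some $S\subseteq U$ has $\|S\|\leq10(\ell+1)$ and
$\|F(S^t)\|>2^{t/2}$.
\item[(b)] There are at most $n+1$ values of $F$ that together cover $U$.
\end{enumerate}
\end{lemma}

\proof
Assume that (a) fails. We claim that for each nonempty $U'\subseteq U$, some
value covers at least half of $U'$. Applying the claim at most $n+1$ times,
each time to the part not yet covered, gives~(b).

Suppose the claim fails for $U'$. Let $s=10(\ell+1)$, and draw
$x_1,\ldots,x_s$ independently and uniformly from $U'$. By Hoeffding's
inequality, a fixed $w$ covers $0.7s$ or more of the draws with probability
at most $e^{-0.08s}<2^{-(\ell+1)}$. There are fewer than $2^{\ell+1}$ strings
$w$, so we can fix draws for which this happens for no $w$. Among the $s^t$
choices of $(i_1,\ldots,i_t)$, fewer than $(0.7s)^t$ give
$F(x_{i_1},\ldots,x_{i_t})$ any one value. So $S=\{x_1,\ldots,x_s\}$ has
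$\|F(S^t)\|>(10/7)^t>2^{t/2}$, a contradiction.
\qed

We now prove the main theorem of this section in a general form.

\begin{theorem}\label{t:general}
Let $\calc$ be closed downwards under $\leq_{ctt}^p$, and let $K$ be
m-complete for $\calc$. Let $h\in\fp^K$ be a function whose graph is in
$\calc$. If, for some $c\geq1$, $h$ is not $c$-certifiable, then $\calc$ has a
T-complete set that is not $\snm$-complete.
\end{theorem}

\proof
Let $h$ be computable with oracle $K$ in time $q(m)$, where $q$ is an
increasing polynomial with $q(m)\geq2m$. Let $\Gamma(\varphi)$ be the
concatenation of the lists $\Gamma_m(\varphi)$ of Lemma~\ref{l:disperser},
over all $m\geq2$ with $q(m)^2\leq|\varphi|$. Let $v(\varphi)$ be the list of
the values of $h$ on the entries of $\Gamma(\varphi)$. Define
\[
B=\{\pair{\varphi,g}\mid \varphi\in K \mbox{ and } g=v(\varphi)\}.
\]
The graph of $h$ many-one reduces to $K$. Hence $B\leq_{ctt}^pK$, and so
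$B\in\calc$.

To decide $\varphi\in K$ with oracle $B$, compute $v(\varphi)$ and ask
whether $\pair{\varphi,v(\varphi)}\in B$. Computing $v(\varphi)$ takes
polynomially many queries to $K$, each of length at most
$\sqrt{|\varphi|}$, and we answer these recursively. The running time
satisfies~(\ref{e:rec}), so $B$ is T-complete.

Let $D$ be the set of lists $\pair{\pair{x_1,y_1},\ldots,\pair{x_t,y_t}}$
with $y_i=h(x_i)$ for every $i$. Then $D\leq_{ctt}^pK$, so $D\in\calc$.
Suppose that $D\snm B$ via $f$. We show that $h$ is $c$-certifiable.

Fix a large $m$, and let $U=\Sigma^m$ and $t=4q(m)^2$. For
$\psi=(x_1,\ldots,x_t)\in U^t$, the list
$\pair{\pair{x_1,h(x_1)},\ldots,\pair{x_t,h(x_t)}}$ is in $D$. So $f$ maps it
to a member $\pair{\varphi,v(\varphi)}$ of $B$. Put $F(\psi)=\varphi$. These
values have length at most some $\ell$ that is polynomial in $m$. Apply
Lemma~\ref{l:cover}.

\begin{description}
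\item[Case (a).]
The advice is $S$, together with the values of $h$ on $S$. The certifier
guesses $\psi\in S^t$ and evaluates $f$ to obtain
$\pair{\varphi,v(\varphi)}$. It accepts $\pair{x,y}$ if $x$ is an entry of
$\Gamma(\varphi)$ and $y$ is the corresponding entry of $v(\varphi)$. Thus it
accepts only correct pairs.

The set $F(S^t)$ contains at least $2^{t/2}/(\ell+1)\geq2^{q(m)^2}$ strings
of a common length. That length is at least $q(m)^2$, so for these strings
$\Gamma_m(\varphi)$ is part of $\Gamma(\varphi)$. By
Lemma~\ref{l:disperser}, $\pair{x,h(x)}$ is accepted for all but at most
$2^m/m^c$ strings $x\in\Sigma^m$.

\item[Case (b).]
The advice consists of the members $\pair{\varphi,v(\varphi)}$ of $B$ for
the at most $m+1$ covering values $\varphi$. On input $\pair{x,y}$, the
certifier guesses a list of $t$ pairs of strings of length at most $q(m)$,
one of them $\pair{x,y}$. It accepts if $f$ maps the list to an advice
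string. In that event the list is in $D$, so $y=h(x)$. Every
$x\in\Sigma^m$ is covered, so every correct pair is accepted.
\end{description}

In either case we have what Definition~\ref{d:hard} requires at length
$m$. So $h$ is $c$-certifiable, contrary to hypothesis.
\qed

For PSPACE and PP, worst-case hardness suffices, by the usual random
self-reduction of a multilinear extension~\cite{BF90,FF93}.

\begin{corollary}\label{c:pspace}
Let $\calc$ be $\pspace$ or $\pp$. Then $\calc$ has a nontrivial T-complete
set that is not $\snm$-complete if and only if
$\calc\not\subseteq\np/\poly$.
\end{corollary}

\proof
Suppose $\calc\subseteq\np/\poly$. Since $\calc$ is closed under
complementation, the characteristic function of each set in $\calc$ is an
${\cal SN}/\poly$ function. So every nontrivial set in $\calc$ is
$\snm$-complete.

For the other direction, note that both classes are closed under
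$\leq_{ctt}^p$ (for PP see~\cite{FR96}). Write an m-complete set as
$K=\{y\mid G(y)>0\}$, where $G=\chi_K$ for PSPACE and $G\in{\rm GapP}$ for
PP. Choose an increasing polynomial $b(n)\geq n$ with
$|G(y)|<2^{b(|y|)}$. Let $r(n)=b(n)+2n+2$. Read a string of length
$m=n\,r(n)$ as a point $a$ of the box $\{0,\ldots,2^{r(n)}-1\}^n$, and put
\[
h(a)=\sum_{y\in\{0,1\}^n}G(y)\prod_{i=1}^n
      \bigl(a_iy_i+(1-a_i)(1-y_i)\bigr).
\]
Let $h$ be $0$ at all other lengths. For PSPACE, $h$ is computable in
polynomial space. For PP, $h\in{\rm GapP}$, because GapP is closed under
products and exponential sums~\cite{FFK94}. In both cases $h\in\fp^K$ and
the graph of $h$ is in $\calc$. By Theorem~\ref{t:general}, it suffices to
show that if $h$ is $2$-certifiable, then $K\in\np/\poly$. (The set that
the theorem then provides is nontrivial, as $\calc\neq\p$.)

Fix a large $n$, and take as advice a prime $P$ with
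$2^{b(n)+1}<P<2^{b(n)+2}$. Call a vector in $\mathbb{F}_P^n$ \emph{good} if it
is the residue of a point $a$ of the box for which $\pair{a,h(a)}$ is
accepted. Each vector is the residue of at least a
$(1-4^{-n})^nP^{-n}\geq P^{-n}/2$ fraction of the box. So at most a $2/m^2$
fraction of the vectors are not good.

Let $y\in\{0,1\}^n$. For uniform $d\in\mathbb{F}_P^n$, each of the points
$y+\tau d$, $1\leq\tau\leq n+1$, is uniform. Since $2(n+1)/m^2<1$, some $d$
makes all of them good. A certifier for $K$ guesses $d$, points of the box
with these residues, and certified values of $h$ at those points. Modulo
$P$, the formula for $h$ is a polynomial of degree at most $n$ in $\tau$
along this line, and its value at $\tau=0$ is $G(y)$. Interpolation
therefore gives $G(y)\bmod P$. This determines $G(y)$, since $|G(y)|<P/2$.
\qed

Both classes contain coNP, and $\conp\subseteq\np/\poly$ collapses the
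polynomial hierarchy to its third level~\cite{Yap83}. So we have the
following.

\begin{corollary}
Unless the polynomial hierarchy collapses, $\pspace$ and $\pp$ each have a
nontrivial T-complete set that is not m-complete.
\end{corollary}

\section{Completeness for NP}\label{s:np}

The set $B$ of Section~\ref{s:pspace} checks that the submitted answers
are exactly right, and an NP machine cannot check a ``no.'' What it can
check is that the submitted answers are lexicographically at most the true
ones, as in the maximization problems of Krentel~\cite{Kre88}. This gives
the reduction a new option, which is to let an auxiliary problem decide
the comparison. We therefore list the auxiliary problems in order of
length. If a short one decides, the reduction has reduced its input to
much shorter instances. If a long one decides, all the short answers must
have been right.

\begin{theorem}\label{t:np}
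If some set in $\np$ is hard to refute, then $\np$ has a T-complete set that
is not $\sntt$-complete, and hence not m-complete.
\end{theorem}

\proof
Let $L\in\np$ be hard to refute, with constant $c$. For a string $\varphi$,
let $y_1,\ldots,y_N$ be the concatenation of
$\Gamma_2(\varphi),\Gamma_3(\varphi),\ldots,
\Gamma_{\lfloor|\varphi|/2\rfloor}(\varphi)$, in this order. Define
\[
v(\varphi)=\chi_L(y_1)\cdots\chi_L(y_N)\,\chi_{\sat}(\varphi),
\qquad
B=\{\pair{\varphi,g}\mid |g|=N+1 \mbox{ and } g\leq_{\rm lex}v(\varphi)\}.
\]
To verify $\pair{\varphi,g}\in B$, guess witnesses for some of the 1s of
$v(\varphi)$, and check that the string with just those 1s is
lexicographically at least $g$. So $B\in\np$. Binary search with oracle $B$
finds $v(\varphi)$, whose last bit is $\chi_{\sat}(\varphi)$. So $B$ is
T-complete.

Let $D=\{\pair{x_1,\ldots,x_t}\mid \mbox{some }x_i\in L\}$, which is in NP.
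Suppose that $D\sntt B$ via $f$. We may assume that every query has the
form $\pair{\varphi,g}$ with $|g|=|v(\varphi)|$. Any other query has answer
``no,'' and can be replaced by a fixed well-formed query with a constant
truth table.

Fix a large $n$, and let $m=\lfloor\sqrt n\rfloor$ and $t=n$. Consider a
tuple $\psi\in(\Sigma^n)^t$, with $f(\psi)=\pair{\alpha,\pair{\varphi,g}}$ and
with $y_1,\ldots,y_N$ derived from $\varphi$ as above. Call $\psi$
\emph{shallow} if one of the following holds.
\begin{enumerate}
\item[(S1)] $\alpha(1)=0$ and $\pair{\varphi,g}\in B$.
\item[(S2)] $\alpha(0)=0$, and there is a $p\leq N$ such that $|y_p|\leq m$,
$g_p=1$, $y_p\notin L$, and $y_j\notin L$ for every $j<p$ with $g_j=0$.
\end{enumerate}
Condition (S2) implies $v(\varphi)<_{\rm lex}g$, that is,
$\pair{\varphi,g}\notin B$. So no shallow tuple is in $D$. Moreover,
shallowness can be certified with polynomially many refutations of strings
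of length at most $m$.

Let $U$ consist of the strings in $\Sigma^n-L$ that are components of no
shallow tuple. We claim that every $\psi\in U^t$ satisfies
\begin{equation}\label{e:deep}
\alpha(0)=0,\qquad v(\varphi)<_{\rm lex}g,\qquad
g_j=\chi_L(y_j)\ \mbox{ whenever }|y_j|\leq m .
\end{equation}
Indeed, $\psi\notin D$, so $\alpha(\chi_B(\pair{\varphi,g}))=0$. Since (S1)
fails, $\pair{\varphi,g}\notin B$, which gives the first two assertions. If
the first position where $g$ and $v(\varphi)$ differ belonged to a $y_p$ of
length at most $m$, then (S2) would hold. The $y_j$ are listed in order of
length, so the third assertion follows.

Apply Lemma~\ref{l:cover} to the function $F(\psi)=\varphi$ on $U^t$. Its
values have length at most some $\ell$ that is polynomial in $n$.

\begin{description}
\item[Case (a).]
With $S$ as advice, accept $y\in\Sigma^m$ if there is a $\psi\in S^t$ whose
query $\pair{\varphi,g}$ has $y_j=y$ and $g_j=0$ for some $j$.
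By~(\ref{e:deep}), this is a refuter for $L$ at length $m$, and it accepts
every nonmember that occurs in $\Gamma_m(\varphi)$ for some
$\varphi\in F(S^t)$. The set $F(S^t)$ contains at least
$2^{n/2}/(\ell+1)\geq2^{2m}$ strings of a common length. By
Lemma~\ref{l:disperser}, the refuter misses at most $2^m/m^c$ strings. Its
size is bounded by a fixed polynomial in $m$, since $n<(m+1)^2$. As $L$ is
hard to refute, this case occurs for only finitely many $n$.

\item[Case (b).]
The advice consists of the covering values $\varphi$, each with its string
$v(\varphi)$. On input $x\in\Sigma^n$, guess a tuple $\psi$ that has $x$ as a
component. Accept if $\psi$ can be certified to be shallow. Accept also if
$f(\psi)=\pair{\alpha,\pair{\varphi,g}}$ with $\alpha(0)=0$, $\varphi$ in the
advice, and $v(\varphi)<_{\rm lex}g$. In both events $\psi\notin D$, so
$x\notin L$. Suppose that at lengths up to $m$ we use refuters that miss
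nothing. Then the first test accepts every nonmember outside $U$, and
by~(\ref{e:deep}) the second accepts every member of $U$.
\end{description}

Let $s(n)$ be the least size such that, at every length up to $n$, $L$ has
a refuter of that size which misses nothing. Case (b) holds for all large
$n$, so $s$ satisfies~(\ref{e:rec}) for some $a$. Thus $s$ is polynomially
bounded, and $L$ is not hard to refute. This contradiction proves the
theorem.
\qed

Which sets are hard to refute? Let $G$ be a polynomial-time computable
function that stretches its input by one bit. Rudich's notion of a
demi-bit~\cite{Rud97} asks that no small nondeterministic circuit reject
the whole range of $G$ and accept a noticeable fraction of all strings. We
need only a weak version of this.

\begin{corollary}
Let $G\in\fp$ satisfy $|G(s)|=|s|+1$. Suppose that, for each polynomial $p$
and all large $m$, no nondeterministic circuit of size $p(m)$ rejects every
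$m$-bit output of $G$ and accepts a quarter of $\Sigma^m$. Then $\np$ has a
T-complete set that is not m-complete.
\end{corollary}

\proof
The range of $G$ is in NP and omits at least half of $\Sigma^m$. So every
polynomial-size refuter misses more than a quarter of $\Sigma^m$, and
Theorem~\ref{t:np} applies.
\qed

If $L\in\np$ is hard to refute with constant $c$, then $\chi_L$ is not
$c$-certifiable. So, by Theorem~\ref{t:general}, the hypothesis of
Theorem~\ref{t:np} also separates the two completeness notions for each of
$\Delta_k^p$, $\Sigma_k^p$, and $\Pi_k^p$, $k\geq2$.

\section{A World in Which the Reducibilities Coincide}\label{s:oracle}

We now show that deterministic hardness does not suffice in all
relativized worlds. As in~\cite{HHH98}, relativization is full: reductions
may query the oracle. The queries of a $\pspace^A$ machine count towards
its space bound. The size of an oracle circuit is its number of gates and
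wires.

\begin{theorem}\label{t:oracle}
There is a recursive oracle $A$ with the following properties.
\begin{enumerate}
\item For every nontrivial $B\in\pspace^A$ and every set $C$, if
$C\leq_T^{p,A}B$, then $C\leq_m^{p,A}B$.
\item Some $L\in\up^A\cap\coup^A$ has, for infinitely many $n$, no
$A$-oracle circuit of size $2^{n^{1/5}}$ on inputs of length $n$.
\end{enumerate}
\end{theorem}

The plan is to write the many-one reductions into the oracle as tables.
The cell for an input $y$ may hold an instance $z$ with
$\chi_B(z)=\chi_C(y)$, or it may simply hold the bit $\chi_C(y)$. The danger
is that the tables give $L$ away. We fill each table in one of two ways.
If a small circuit could already decide the relevant part of $B$, we write
down the bits, which tell it nothing new. Otherwise $B$ has a hard core, on
which members and nonmembers look alike, and we draw the instances from
it. Later tables depend on earlier ones, so the analysis must tolerate
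arbitrary short hints about the oracle.

\begin{definition}
Fix $n$. A \emph{world} is a random variable $W$ with finite range,
together with bits $(Y_x)_{x\in\Sigma^n}$ determined by $W$ and a finite
list of functions of $W$, called \emph{probes}.

A \emph{$u$-attack} has two phases. First, an arbitrary randomized
procedure that sees all of $W$ produces a \emph{hint} of $u$ bits. Then a
randomized algorithm of unlimited running time receives the hint and an
independent uniform $x\in\Sigma^n$. It evaluates at most $u$ probes,
adaptively, and \emph{wins} if it outputs $Y_x$. We write $\suc(W,u)$ for
the supremum of the winning probability over all $u$-attacks.
\end{definition}

Our first lemma is a form of Unruh's presampling~\cite{Unr07} (see
also~\cite{CDGS18}). We include a proof because we need it for cells whose
distributions depend on $W$.

\begin{lemma}\label{l:presample}
Let $W$, a table $R=(R_e)_{e\in E}$, and a $u$-bit string $H$ be jointly
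distributed, with finite ranges. Suppose the cells $R_e$ are independent
given $W$. Let a randomized procedure receive $W$ and $H$, read at most $q$
cells adaptively, and accept or reject.

Then there is a random partial table $\rho$ with at most $qu^3$ cells,
jointly distributed with $(W,H)$ and independent of the procedure's coins,
such that the following change alters the acceptance probability by at
most $1/u$. Cells in the domain of $\rho$ are read from $\rho$, and each
other cell $e$ is sampled afresh from the law of $R_e$ given $W$.
\end{lemma}

\proof
Run the procedure $u^3$ times on the same $(W,H,R)$, with independent
coins. Let $\tau_j$ be the coins and answers of run $j$. Let $P$ be the joint
law of $(W,H,\tau_1,\tau_2,\ldots)$. Let $Q$ be the law obtained when $R$ is
first resampled given $W$, independently of $H$. By data processing, the
relative entropy of $P$ with respect to $Q$ is at most
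$I(H;R\mid W)\leq u$.

By the chain rule, for some $j$ the two conditional laws of $\tau_j$ given
$(W,H,\tau_1,\ldots,\tau_{j-1})$ have relative entropy at most $u^{-2}$, on
average under $P$. By the inequalities of Pinsker and Jensen, their
average statistical distance is at most $1/u$. Let $\rho$ record the cells
read before run $j$. Under $P$, run $j$ is the original experiment. Under
$Q$, given the past, the unread cells are still independent and have their
original laws given $W$. So run $j$ is then the modified experiment.
\qed

The next lemma is a hard-core lemma in the manner of
Impagliazzo~\cite{Imp95}, proved by boosting~\cite{FSc97,KS03}. Here the hard
core varies with $W$, and outside an event $O$ the prediction is exact.

Let $V=(V_z)_{z\in Z}$ be bits determined by $W$, where
$1\leq\|Z\|\leq2^\lambda$. Write $\sigma_z=2V_z-1$. A \emph{$w$-test} is a
function $\theta(z,W)\in[-1,1]$ that can be computed from $z$, a $w$-bit
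string determined by $W$, and at most $w$ adaptively chosen probes.

\begin{lemma}\label{l:core}
For every $w\geq1$ and $\delta\in(0,1]$, there are an integer
$r\leq4(\lambda+1)/\delta^2$, an event $O$ determined by $W$, and
distributions $\pi_W$ on $Z$, such that the following hold.
\begin{enumerate}
\item There is an $r(w+1)$-bit string determined by $W$ such that, whenever
$O$ fails, each $V_z$ can be computed from $z$, that string, and $rw$ probes.
\item Every $w$-test $\theta$ satisfies
$\E\bigl[1_O\sum_z\pi_W(z)\,\sigma_z\,\theta(z,W)\bigr]\leq\delta$.
\end{enumerate}
\end{lemma}

\proof
We maintain real scores $s_z(W)$, initially $0$. Given the scores, put
\[
\Lambda=\sum_z e^{-\sigma_zs_z},\qquad
\pi_W(z)=e^{-\sigma_zs_z}/\Lambda,\qquad
O=\{\Lambda\geq1\}.
\]
As long as some test $\theta$ violates Part~2, add
$(\delta/2)\,1_O\,\theta(z,W)$ to each $s_z$.

Since $e^a\leq1+a+a^2$ for $|a|\leq1$, on $O$ such a round multiplies
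$\Lambda$ by at most
$1-(\delta/2)\sum_z\pi_W(z)\sigma_z\theta(z,W)+\delta^2/4$. Off $O$ it changes
nothing. Hence $\E[\ln\Lambda]$ falls by at least $\delta^2/4$. Initially
$\ln\Lambda\leq\lambda$. At all times $\ln\Lambda\geq-1/2$, because
$\ln\Lambda$ changes only when it is nonnegative, and then by at most $1/2$.
So the process stops after $r\leq4(\lambda+1)/\delta^2$ rounds, and Part~2
then holds.

For Part~1, record the test's string and the bit $1_O$ from each round.
With this record, $s_z$ can be computed using $rw$ probes. If $\Lambda<1$,
every term $e^{-\sigma_zs_z}$ is less than $1$, so $\sigma_z$ is the sign of
$s_z$.
\qed

We can now add one table at a polynomial cost. Let $W$, $V$, and $\lambda$ be
as above. Let $E$ be a set of at most $2^\lambda$ cells. Suppose each
$e\in E$ has a bit $b_e(W)$ that can be computed with at most $\lambda$
adaptive look-ups, each of which is a probe or a coordinate of $V$. The
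\emph{valid values} for $e$ are the bit $b_e$ itself and the elements
$z\in Z$ with $V_z=b_e$. (Bits are regarded as distinct from elements
of~$Z$.)

\begin{lemma}\label{l:table}
There is an absolute constant $u_*$ such that, for every integer
$u\geq\max(\lambda,u_*)$, there is a random table $R=(R_e)_{e\in E}$ of valid
values with the following property. Let $W'=(W,R)$ be the world that has
the same bits $Y_x$ as $W$, and whose probes are those of $W$ and the cells
$R_e$. Then
\[
\suc(W',u)\leq\suc(W,u^{13})+3/u .
\]
\end{lemma}

\proof
Apply Lemma~\ref{l:core} with $w=5u^5$ and $\delta=u^{-2}$, so that
$r\leq8u^5$. Given $W$, choose the cells independently, as follows. If $O$
holds and some $z$ has $V_z=b_e$, draw $R_e$ from $\pi_W$ conditioned on
$V_z=b_e$. Otherwise let $R_e=b_e$. All these values are valid.

Consider a $u$-attack on $W'$, with hint $H$. We may assume that it never
reads a cell twice. We turn it into an attack on $W$ in three steps.

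\medskip\noindent\underline{Step 1: Presampling.}
Apply Lemma~\ref{l:presample} to the procedure that chooses $x$, runs the
attack, and accepts if the attack wins. At a cost of $1/u$ in winning
probability, we may answer cells from a partial table $\rho$ with at most
$u^4$ cells, and answer all other cells by fresh samples. Call those other
cells \emph{new}. The triple $(W,H,\rho)$ is independent of $x$ and of the
attack's coins.

\medskip\noindent\underline{Step 2: Replacing the new cells.}
Given $W$, let $z_1,\ldots,z_u$ be independent samples from $\pi_W$. In hybrid
$i$, where $0\leq i\leq u$, the first $i$ new cells are answered as in
Step~1. For $j>i$, the $j$th new cell $e$ is answered by $z_j$ if $O$ holds,
and by $b_e$ if it does not. Hybrid $u$ is the experiment of Step~1. We claim
that the winning probabilities in hybrids $i-1$ and $i$ differ by at most
$2\delta$.

The two hybrids are identical off $O$. Fix $x$, the attack's coins, and the
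auxiliary randomness that generates from $W$ the following data: $H$,
$\rho$, the answers to the first $i-1$ new cells, and $z_{i+1},\ldots,z_u$.
These data are now functions of $W$. So is the bit $b=b_e$ of the $i$th new
cell $e$. Let $\theta(z,W)\in\{0,1\}$ indicate that the attack wins when this
cell is answered by $z$ and the later new cells by $z_{i+1},z_{i+2},\ldots$.
If there is no $i$th new cell, then $\theta$ does not depend on $z$; take
$b=0$, and there is no difference to bound for that $W$.

The data just listed, together with $b$ and $Y_x$, fit into $w$ bits when $u$
is large. From them, $\theta(z,W)$ is computed by rerunning the attack, with
at most $u$ probes of $W$. So, with $\beta=2b-1$, both $\beta\theta$ and
$-\beta\theta$ are $w$-tests.

On $O$, let $\kappa\in[0,1]$ be the winning probability given $W$ in hybrid
$i$. In hybrid $i-1$ it is $\sum_z\pi_W(z)\theta(z,W)$. Put
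$\mu=\sum_z\pi_W(z)\sigma_z$. The weights $\pi_W(z)(1+\beta\sigma_z)$ equal
$2\pi_W(z)$ where $V_z=b$ and vanish elsewhere, and they sum to
$1+\beta\mu$. Therefore
\[
\sum_z\pi_W(z)(1+\beta\sigma_z)\,\theta(z,W)=(1+\beta\mu)\,\kappa .
\]
This also holds when no $z$ has $V_z=b$, as both sides are then $0$.
Rearranging,
\[
\kappa-\sum_z\pi_W(z)\theta(z,W)
 =\sum_z\pi_W(z)\,\sigma_z\,\beta\theta(z,W)-\beta\mu\kappa .
\]
Multiply by $1_O$ and take expectations. By Lemma~\ref{l:core}, the first
term on the right contributes at most $\delta$ in absolute value. The sign
of $\mu$ is itself a $w$-test, so $\E[1_O|\mu|]\leq\delta$, and the second term
also contributes at most $\delta$. Averaging over the fixed randomness
proves the claim. Hence hybrids $0$ and $u$ differ by at most
$2u\delta=2/u$.

\medskip\noindent\underline{Step 3: Simulating hybrid $0$.}
Take as the hint $H$, $\rho$, the bit $1_O$, the samples $z_1,\ldots,z_u$, and
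the string from Part~1 of Lemma~\ref{l:core}. This has $O(u^{10})$ bits and is
independent of $x$. If the event $O$ holds, the new cells are answered from
the hint. If it fails, each $b_e$ is computed with $\lambda$ look-ups, each
costing at most $\max(1,rw)$ probes of $W$. In all, $O(u^{12})$ probes are
used. So for large $u$, hybrid $0$ is a $u^{13}$-attack on $W$.
\qed

The world we start from hides each bit $Y_x$ at a random location.

\begin{lemma}\label{l:base}
Let $W_0$ consist of independent uniform pairs
$(Y_x,w_x)\in\{0,1\}\times\Sigma^n$, for $x\in\Sigma^n$. Let its probes be the
questions ``is $(Y_x,w_x)$ equal to $(b,w)$?'' Then
$\suc(W_0,u)\leq 1/2+1/u+3u^4/2^n$.
\end{lemma}

\proof
Apply Lemma~\ref{l:presample}, with a constant in the role of $W$ and the
pairs as the cells. The procedure chooses $x$, runs the attack, and finally
reads cell $x$ to see whether the attack has won. It reads at most $u+1$
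cells. So $x$ is in the domain of $\rho$ with probability at most
$2u^4/2^n$. Otherwise cell $x$ is fresh. If all probes to it were answered
``no,'' the attack would win with probability $1/2$. The true answers differ
from these with probability at most $u/2^{n+1}$.
\qed

\noindent{\bf Proof of Theorem~\ref{t:oracle}:}\quad
Let $p_i(n)=n^i+i$. Let $(S_i,M_i)_{i\geq1}$ be an effective enumeration of
pairs of clocked machines. Here $S_i$ is an oracle machine that always halts
and uses space at most $p_i$, and $M_i$ has two oracles and runs in time
$p_i$. Every pair consisting of a polynomial-space machine and a
polynomial-time reduction is to be represented.

\medskip\noindent\emph{The tables.}
For $t\geq1$, let $\lambda_t=2^{2^t}$, and let $i=i(t)$ be the integer such
that $t$ is an odd multiple of $2^{i-1}$. Table $t$ serves the pair
$(S_i,M_i)$. Put
\[
Z_t=\{z\mid p_i(|z|)\leq\lambda_t\},\qquad
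E_t=\{y\mid p_i(p_i(|y|))\leq\lambda_t\}.
\]
Both sets have at most $2^{\lambda_t}$ elements, and $Z_t$ is nonempty. For
$z\in Z_t$, let $V_z$ be the output of $S_i^A(z)$. For $y\in E_t$, let $b_y$ be
the output of $M_i(y)$ with oracles $L(S_i^A)$ and $A$. All these bits depend
only on $A^{\leq\lambda_t}$. Moreover, $b_y$ is computed with at most
$\lambda_t$ look-ups in $V$ and $A^{\leq\lambda_t}$.

Table $t$ has one cell for each $y\in E_t$, and that cell will hold a valid
value. We store the table on the strings of length $2\lambda_t$. The first
half of such a string names a cell, and the second half names a bit
position in that cell's value. Note that
$\lambda_t<2\lambda_t\leq\lambda_{t+1}$.

\medskip\noindent\emph{The hard set.}
Let $n_1$ be a sufficiently large number of the form $\lambda_s$, and let
$n_{k+1}=2^{n_k}$, which is again of this form. For each $x$ of length $n_k$,
the oracle will contain exactly one string $xbw$ with $b\in\{0,1\}$ and
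$|w|=n_k$. These strings have odd length, so they do not clash with the
tables. The oracle contains nothing else. Thus
\[
L=\{x\mid |x|\in\{n_1,n_2,\ldots\}\mbox{ and }
   (\exists w\in\Sigma^{|x|})[x1w\in A]\}
\]
is in $\up^A\cap\coup^A$.

\medskip\noindent\emph{Construction of $A$.}
We define $A$ in order of length. A table that is not assigned to a stage
below is filled with the bits $b_y$.

\medskip\noindent\underline{Stage $k$:}
Let $n=n_k=\lambda_s$ and $T=2^{\lceil n^{1/5}\rceil}$. The oracle has been
fixed on all strings of length at most $2n$. This stage is assigned the
strings of length $2n+1$, and tables $s+1,\ldots,s+J$, where $J$ is the
largest integer with $2\lambda_{s+J}\leq T$. Since $T<n_{k+1}$, the stages do
not overlap. From $\lambda_{s+J}=n^{2^J}$ we get $2^J\leq n^{1/5}$, and so
$13^J\leq n^{3/4}$. Define
\[
u_J=T^3,\qquad u_{j-1}=u_j^{13}\quad(1\leq j\leq J).
\]
Then $\log_2u_0=O(n^{19/20})$.

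Let $W_0$ be the world of Lemma~\ref{l:base}, and put the strings $xY_xw_x$
into the oracle. For $j=1,\ldots,J$, obtain $W_j$ from $W_{j-1}$ by adding
table $s+j$ according to Lemma~\ref{l:table}, with $\lambda=\lambda_{s+j}$ and
$u=u_j$. The lemma applies because $u_j\geq T\geq\lambda_{s+j}$, and because
each oracle query of length at most $\lambda_{s+j}$ is answered by at most
one probe of $W_{j-1}$. Chaining the bounds gives
\[
\suc(W_J,T^3)\leq\frac12+\frac1{u_0}+\frac{3u_0^4}{2^n}+\frac{3J}{T^3}<1,
\]
as $n\geq n_1$ is large.

Each outcome of $W_J$ determines the oracle on all strings of length at
most $T$, and each query of such a length is answered by at most one probe.
Suppose that for every outcome some oracle circuit of size $T$ computed
$x\mapsto Y_x$. Taking a description of that circuit as the hint would give
a $T^3$-attack that always wins, which is impossible. So there is a choice
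of the strings of length $2n+1$, and of valid tables $s+1,\ldots,s+J$, for
which no such circuit exists. Find the first such choice by exhaustive
search, and make it part of $A$.

\medskip\noindent\emph{This ends the construction of $A$.}

\medskip
The oracle is recursive. A circuit of size $T$ cannot ask queries longer
than $T$, so later stages do not undo stage $k$. This proves Part~2.

For Part~1, choose $i$ such that $B=L(S_i^A)$ and $M_i$ decides $C$ with
oracles $B$ and $A$. On input $y$, the many-one reduction finds the least $t$
with $i(t)=i$ and $y\in E_t$. The numbers $t$ with $i(t)=i$ are spaced $2^i$
apart, and $\lambda_{t+1}=\lambda_t^2$. So $\lambda_t$ is bounded by a
polynomial in $|y|$, and the reduction can read cell $y$ of table $t$. If the
cell holds a string $z$, the reduction outputs $z$. If it holds a bit, the
reduction outputs a fixed member or a fixed nonmember of $B$ accordingly.
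The cell is valid and $b_y=\chi_C(y)$, so the reduction is correct.
\qed

In particular, the conjecture of Ladner, Lynch, and Selman fails in this
world.

\begin{corollary}
There is a recursive oracle $A$ such that $\p^A\neq\np^A$, and
$\leq_T^{p,A}$ and $\leq_m^{p,A}$ coincide on the nontrivial sets in $\np^A$.
\end{corollary}

A T-complete set for a class that contains $L$ must be nontrivial. So we
also obtain the opposite extreme to the world of~\cite{HHH98}.

\begin{corollary}
There is a recursive oracle $A$ such that
$\np^A\not\subseteq\p^A/\poly$ and, for every class $\calc$ with
$\up^A\cap\coup^A\subseteq\calc\subseteq\pspace^A$, the
$\leq_T^{p,A}$-complete sets for $\calc$ are exactly the
$\leq_m^{p,A}$-complete sets for $\calc$.
\end{corollary}

To sum up, for PSPACE and PP, worst-case hardness against nondeterministic
circuits separates Turing from many-one completeness, and worst-case
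hardness against deterministic circuits does not do so in all relativized
worlds. For NP a gap remains. Theorem~\ref{t:np} needs average-case
hardness at all large lengths. Our oracle, on the other hand, supplies
hardness only at infinitely many lengths, and Part~1 of
Theorem~\ref{t:oracle} forces $\np^A=\conp^A$. Does the noncollapse of the
polynomial hierarchy already separate the two notions of NP-completeness,
or is there a world with $\np\neq\conp$ in which they agree?

\end{document}
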